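\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
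\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Sch}{\overline{\Gr^\la}}
\newcommand{\Sl}[1]{\Gr^{\overline\la}_{#1}}
\newcommand{\Gm}{G_1[[t^{-1}]]}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\begin{center}
{\Large\bf Kirillov--Reshetikhin modules and quantizations of\\ Schubert varieties in the affine Grassmannian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\small\begin{quote}
\noindent{\em Abstract.}
We quantize the spherical Schubert varieties in the affine Grassmannian of any simple group, as projective varieties. The quantized homogeneous coordinate ring is a quadratic noetherian domain. Its graded pieces are dual to finite-dimensional modules over the Yangian, which for generic parameters are tensor products of Kirillov--Reshetikhin modules. The truncated shifted Yangian of each transverse slice is the quotient of this one algebra by explicit linear relations. Up to a twist, every nontrivial simple module comes from exactly one of these quotients. We also prove a Borel--Weil theorem which locates Kirillov--Reshetikhin modules inside truncated Yangians, and use it to quantize the neutral component of the thick affine Grassmannian.
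\end{quote}}

\section{Introduction}

Kamnitzer, Webster, Weekes and Yacobi \cite{KWWY} introduced truncated shifted Yangians in order to quantize transverse slices in the affine Grassmannian. These slices are affine pieces of projective Poisson varieties, the Schubert varieties, and each piece was quantized on its own. In this paper we quantize the Schubert varieties themselves. We show that the truncated shifted Yangians belonging to one Schubert variety fit together into a single noncommutative projective variety, whose homogeneous coordinate ring is made of finite-dimensional representations of the Yangian.

\subsection{Schubert varieties and their slices}
Let $G$ be a simply connected simple group and let $\Gr$ be the affine Grassmannian of its adjoint form. A dominant coweight $\la$ gives a Schubert variety $\Sch$, which is a Poisson subvariety of $\Gr$. The level one line bundle $\cL$ gives it the homogeneous coordinate ring
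\[
\bar R=\bigoplus_{k\ge0}H^0(\Sch,\cL^k).
\]
This ring has a second grading, by loop rotation.

For each dominant $\mu\le\la$ there is a transverse slice $\Sl\mu\subset\Sch$, and the $G$-translates of these slices cover $\Sch$. Each slice is a linear section of the cone $\operatorname{Spec}\bar R$. Namely, there are a point $v_\mu$ of the cone and a number $\ep(\mu)$ such that the slice is given by the equations $\phi=\phi(v_\mu)$, for all linear forms $\phi$ of loop degree at most $\ep(\mu)$. We will deform this whole picture.

\subsection{The Kirillov--Reshetikhin algebra}
The truncated shifted Yangian $Y^\la_\mu(\bc)$ depends on a parameter $\bc$, which is the list of roots of monic polynomials $C_i$ of degrees $\al_i(\la)$. Let $d\in\{1,2,3\}$ be the lacing number of $G$. We define a finite-dimensional module $W_k$ over the Yangian $Y$, with highest weight $C_i(u+kd)/C_i(u)$. For generic $\bc$ it is a tensor product of Kirillov--Reshetikhin modules. After a shift of the spectral parameter in the first factor, $W_{k+l}$ maps to $W_k\otimes W_l$. The transposes of these maps make
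\[
R=R^\la(\bc)=\bigoplus_{k\ge 0}R_k,\qquad R_k=W_k^*,
\]
into an associative algebra, on which $G\times\C^\times$ acts. Each $R_k$ has a filtration $R_k^{\le a}$. We write $\bar\phi$ for the image of $\phi\in R_k^{\le a}$ in the graded piece of degree $a$.

\begin{itheorem}\label{A}
Let $\la$ and $\bc$ be arbitrary.
\begin{enumerate}
\item The algebra $R$ quantizes $\Sch$: we have $\gr R=\bar R$, and the commutator induces the standard Poisson structure on $\Sch$. Moreover $R$ is a noetherian Auslander--Gorenstein domain, generated by $R_1$ with quadratic relations.
\item For every dominant $\mu\le\la$ there is an isomorphism
\[
Y^\la_\mu(\bc)\cong R\big/\big(\phi-\bar\phi(v_\mu):\phi\in R_1^{\le\ep(\mu)}\big).
\]
\item Every simple $R$-module on which $R_1$ acts nontrivially is the twist by an element of $G\times\C^\times$ of a simple $Y^\la_\mu(\bc)$-module, for exactly one dominant $\mu\le\la$.
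\end{enumerate}
\end{itheorem}

The main step is the construction of the map $R\to Y^\la_\mu(\bc)$. It is given by the matrix coefficients of an intertwining operator, which we build from difference operators by solving a triangular recursion.

When $\mu=0$ the construction can be reversed. Let $\tau$ be the automorphism of $Y$ which shifts the spectral parameter by $d$, and let $S$ be the antipode. Then $Y$ acts on the right on itself, and on each of its quotient algebras, by
\begin{equation}\label{eq:twisted}
b\triangleleft_k y=\sum S^{-1}(y_{(2)})\,b\,\tau^k(y_{(1)}).
\end{equation}

\begin{itheorem}\label{B}\mbox{}
\begin{enumerate}
\item Suppose that $\la$ is in the coroot lattice and $k\ge1$. Under $\triangleleft_k$, the algebra $Y^\la_0(\bc)$ has a largest finite-dimensional submodule. It is generated by $1$ and is isomorphic to $W_k^*$.
\item The subspaces $\cR_k=1\triangleleft_kY$ of $Y$ satisfy $\cR_k\cR_l=\cR_{k+l}$, and $\gr\cR_k$ is the graded dual of the integrable vacuum module of level $k$ over the affine Lie algebra. Thus $\bigoplus_k\cR_k$ quantizes the neutral component of the thick affine Grassmannian. It maps onto $R^\la(\bc)$ for all $\bc$ and all $\la$ in the coroot lattice.
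\end{enumerate}
\end{itheorem}

\subsection{Motivation and relation to other work}
It was shown in \cite{KWWY} that $Y^\la_\mu(\bc)$ quantizes a scheme supported on the slice. The theory of Coulomb branches later showed that this scheme is reduced \cite{BFN,NW}. The equations for the slice conjectured in \cite{KWWY} are correct in type A \cite{KMWY}, but Besson, Hong and Yu showed that they can define a nonreduced scheme in other types \cite{BHY1,BHY2}. Theorem \ref{A} gives a finite presentation of $Y^\la_\mu(\bc)$ in every type, whose classical limit defines the reduced slice.

Our proofs rest on three groups of known results, stated as Theorems \ref{th:geom}, \ref{th:KR} and \ref{th:slices}. One of them is that Kirillov--Reshetikhin modules have the dimensions of affine Demazure modules. Theorem \ref{A} lifts this equality to the level of algebras. The commutative deformation of $\bar R$ with parameter $\bc$ was described by Dumanski, Feigin and Finkelberg \cite{DFF}, and our proof of flatness is modelled on theirs. Maps between Kirillov--Reshetikhin modules of different lengths were used by Hernandez and Jimbo \cite{HJ}. The noncommutative resolutions of Schubert varieties in \cite{DK} are different objects, being sheaves of algebras on the undeformed variety.

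The recursion for our intertwining operator is of the kind used by Gautam, Toledano Laredo and Wendlandt to construct a triangular factor of the $R$-matrix \cite{GTLW}. Another link between $R$-matrices and truncation was found by Hernandez and Zhang \cite{HZ}. Theorem \ref{A}(3) is analogous to the stratification of the representations of quantized function algebras by Soibelman and Joseph \cite{So,J}. Theorem \ref{B} is analogous to the description by Joseph and Letzter of the locally finite part of a quantum group \cite{JL}. A shift proportional to the level also occurs in the quantum vacuum modules of Etingof and Kazhdan \cite{EK}.

\section{Schubert varieties and their slices}

\subsection{Notation}
Let $\fg$ be the Lie algebra of $G$, let $B$ be a Borel subgroup, and let $\al_i$ be the simple roots. We normalize the invariant form so that the numbers $d_i=(\al_i,\al_i)/2$ are coprime positive integers, and we use it to identify the Cartan subalgebra with its dual. Put $d=\max d_i$ and $a_{ij}=(\al_i,\al_j)/d_i$. For each positive root choose root vectors with $(e_\al,f_\al)=1$, and put $h_i=[e_i,f_i]$. Let $\rho^\vee$ be the coweight with $\al(\rho^\vee)=\hgt(\al)$.

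Coweights are those of the adjoint group. For a coweight $\nu$ we set
\[
\nu_i=\al_i(\nu),\qquad \ep(\nu)=\tfrac d2(\nu,\nu).
\]
We fix a dominant coweight $\la=\omega^\vee_{i_1}+\dots+\omega^\vee_{i_n}$. The letter $\mu$ always denotes a dominant coweight with $\mu\le\la$, and $\mu_0$ is the smallest of these. The dual of a left module is regarded as a right module, by $(\phi\cdot y)(w)=\phi(yw)$.

Let $\Gr=G_{\rm ad}((t^{-1}))/G_{\rm ad}[t]$, let $\Gm$ be the kernel of $G[[t^{-1}]]\to G$, and put
\[
\Gr^\la=G[t]\,t^{-\la},\qquad \Gr_\mu=\Gm\, t^{-\mu},\qquad \Sl\mu=\Sch\cap\Gr_\mu .
\]
In \cite{KWWY} these varieties are labelled by $-w_0\la$ and $-w_0\mu$.

\subsection{The homogeneous coordinate ring}
The component of $\Gr$ containing $\Sch$ is a partial flag variety of the affine Kac--Moody group. Let $\cL$ be the ample generator of its Picard group, and let $L_k$ be the irreducible integrable module of level $k$ corresponding to $\cL^k$. The point $t^{-\mu}$ corresponds to an extremal vector $v_\mu\in L_1$ of weight $d\mu$. The Demazure modules
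\[
D_k=U(\fg[t])\,v_\la^{\otimes k}\subset L_k\subset L_1^{\otimes k}
\]
exhaust $L_k$ as $\la$ varies.

We grade these modules by \textbf{loop degree}, so that $t$ has degree $1$ and $v_\mu$ has degree $-\ep(\mu)$. The linear form $p_\mu\in D_1^*$ dual to $v_\mu$ then has degree $\ep(\mu)$. We call $k$ the \textbf{level}.

\begin{theorem}\label{th:geom}\mbox{}
\begin{enumerate}
\item The variety $\Sch$ is normal, and the complement of $\Gr^\la$ has codimension at least $2$.
\item We have $\bar R_k=D_k^*$. The ring $\bar R$ is a Cohen--Macaulay domain, generated by $\bar R_1$ with quadratic relations.
\item The dimension of $D_k$ is the product of the corresponding dimensions for $\omega^\vee_{i_1},\dots,\omega^\vee_{i_n}$.
\end{enumerate}
\end{theorem}

See \cite[Chapter 8]{Ku} for (1) and (2), together with \cite[\S4]{HLR} for the quadratic relations. Part (3) is proved in \cite{FL1}.

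The ring $\bar R$ is also Gorenstein. This is clear for $\la=0$. Otherwise, the weights of the tangent space to $\Gr^\la$ at $t^{-\la}$ add up to $-\sum_{\al>0}\al(\la)\al=-h^\vee d\la$, where $h^\vee$ is the dual Coxeter number. So the canonical bundle of $\Gr^\la$ is $\cL^{-h^\vee}$, and the canonical module of $\bar R$ is $\bar R(-h^\vee)$.

Let $\bar R_k[a]$ be the part of loop degree $a\in k\ep(\la)+\Z$. The top degree of $L_k$ is $-k\ep(\mu_0)$, and only vectors of top degree are killed by $\fg t$. Hence $\bar R_k[a]=0$ for $a<k\ep(\mu_0)$, and
\begin{equation}\label{eq:gen}
\bar R_k[a+1]=\bar R_k[a]\cdot\fg t\qquad\text{for }a\ge k\ep(\mu_0).
\end{equation}
The same holds for the graded dual of $L_k$.

We need the following form of the presentation of Demazure modules (compare \cite{FL2}).

\begin{lemma}\label{le:dem}
Let $M$ be a $\fg[t]$-module generated by a vector $v$ such that, for all $i$ and all $r\ge0$,
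\[
e_it^r\,v=0,\quad h_it^r\,v=\delta_{r0}\,kd\la_i\,v,\quad f_it^{r+\la_i}\,v=0,\quad f_i^{\,kd\la_i/d_i+1}v=0 .
\]
Then $M$ is a quotient of $D_k$.
\end{lemma}
\begin{proof}
We may take $M$ to be the universal such module, which is graded. Taking commutators gives $f_\al t^r v=0$ for $r\ge\al(\la)$. So $M$ is spanned by monomials in finitely many $f_\al t^r$ applied to $v$, and its weight spaces are finite-dimensional. It is integrable over $\fg$ with weights bounded above, so it is finite-dimensional. Being graded, it integrates to a representation of $G(\C[t]/t^N)$ for large $N$.

The stabilizer of $t^{-\la}$ is connected, with Lie algebra $\mathfrak b[t]\oplus\bigoplus_{\al>0}f_\al t^{\al(\la)}\C[t]$. It acts on $v$ by the same character as on $v_\la^{\otimes k}$. Matrix coefficients therefore embed $M^*$ in $H^0(\Gr^\la,\cL^k)$, which equals $D_k^*$ by Theorem \ref{th:geom}.
\end{proof}

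\subsection{Slices as linear sections}
The function $p_\mu$ has no zeros on $\Sl\mu$. We embed the slice in the cone $\operatorname{Spec}\bar R\subset D_1$ by the normalization $p_\mu=1$. An element of $\bar R_k[a]$ then restricts to a function of degree $a-k\ep(\mu)$ for the usual grading of $\cO(\Sl\mu)$. This grading is nonnegative, with only the constants in degree zero.

\begin{lemma}\label{le:linear}
The slice $\Sl\mu$ is normal and irreducible. Its ideal in $\bar R$ is generated by the elements $\phi-\phi(v_\mu)$ with $\phi\in\bar R_1[a]$ and $a\le\ep(\mu)$. The function $p_\la$ is not identically zero on it.
\end{lemma}
\begin{proof}
The ring $\bar R/(p_\mu-1)$ is the coordinate ring of the open set $U=\Sch\cap t^{-\mu}\Gr_0$. Let $N_\mu\subset G[t]$ be the unipotent group whose Lie algebra is spanned by the $f_\al t^r$ with $0\le r<\al(\mu)$. We have the standard decomposition $t^{-\mu}\Gr_0\cong N_\mu\times\Gr_\mu$. Since $N_\mu$ preserves $\Sch$, it gives $U\cong N_\mu\times\Sl\mu$. This proves the first claim.

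The coordinates on $N_\mu$ have degree $\le0$. So the ideal of the slice in $\cO(U)$ is generated by the homogeneous functions of degree $\le0$ which vanish at $v_\mu$. Such a function is a combination of nonconstant monomials of degree $\le 0$ in the homogeneous elements $\phi-\phi(v_\mu)$, and each of these monomials has a factor of degree $\le0$. This proves the second claim.

A point of $\Gr^\la\cap\Gr_\mu$ has a nonzero component in the irreducible $\fg$-module $U(\fg)v_\la$. So $p_\la$ is nonzero at one of its $B$-translates. Since $B$ preserves $\Sl\mu\subset\Sch$, the last claim follows.
\end{proof}

\subsection{The Poisson structure}\label{se:poisson}
We use the $G$-invariant Poisson structure on $\Gr$ defined by the Manin triple $(\fg((t^{-1})),\fg[t],t^{-1}\fg[[t^{-1}]])$, as in \cite[\S2.3]{KWWY}. Its Hamiltonian vector fields have the following standard description. For a function $f$ on $\Gr_\mu$, define $\nabla f(x)\in\fg[t]$ to be the differential at $g=1$ of the function $g\mapsto f(gx)$ on $\Gm$. Then
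\begin{equation}\label{eq:ham}
\{f,\varphi\}(x)=\frac{d}{ds}\Big|_{s=0}\varphi\big(e^{-s\nabla f(x)}x\big).
\end{equation}

The slice is a Poisson subvariety, and $\Gr^\la\cap\Gr_\mu$ is an open symplectic leaf in it \cite[Theorem 2.5]{KWWY}. Consequently the zero set of a nonzero Poisson ideal in $\cO(\Sl\mu)$ misses this leaf, and has codimension at least $2$.

\section{Yangians}

\subsection{The Drinfeld Yangian}
Let $Y$ be the Yangian of $\fg$ in Drinfeld's presentation at $\hbar=1$ (see \cite[\S3.1]{KWWY}). Its generators $e_{i,r},f_{i,r},h_{i,r}$, $r\ge0$, are collected in the series
\[
e_i(u)=\sum_r e_{i,r}u^{-r-1},\quad f_i(u)=\sum_r f_{i,r}u^{-r-1},\quad h_i(u)=1+\sum_r h_{i,r}u^{-r-1}.
\]
We have $[e_{i,r},f_{j,s}]=\delta_{ij}h_{i,r+s}$, and the generators with $r=0$ generate the Hopf subalgebra $U(\fg)$. Let $Y^0$ be the commutative subalgebra generated by the $h_{i,r}$. Let $Y^\ge$ and $Y^\le$ be generated over $Y^0$ by the $e_{i,r}$ and by the $f_{i,r}$ respectively.

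By \cite[Lemma 2.5]{HZ}, the coproduct satisfies
\begin{equation}\label{eq:cop}
\begin{aligned}
\Delta e_i(u)&=e_i(u)\otimes1+h_i(u)\otimes e_i(u)+\cdots,\\
\Delta h_i(u)&=h_i(u)\otimes h_i(u)+\cdots,\\
\Delta f_i(u)&=f_i(u)\otimes h_i(u)+1\otimes f_i(u)+\cdots .
\end{aligned}
\end{equation}
The omitted terms lie in $Y^\le\otimes Y^\ge$, and both of their factors have nonzero weight.

Write $\log h_i(u)=\sum_r t_{i,r}u^{-r-1}$ and $b=(\al_i,\al_j)$. The defining relations give
\[
[t_{i,0},e_{j,r}]=b\,e_{j,r},\quad [t_{i,1},e_{j,r}]=b\,e_{j,r+1},\quad [t_{i,2},e_{j,r}]=b\,e_{j,r+2}+\tfrac{b^3}{12}e_{j,r},
\]
and the same formulas with opposite signs for $f_{j,r}$. So there are a linear combination $P$ of the $t_{i,1}$, and a linear combination $P_2$ of the $t_{i,2}$ and $t_{i,0}$, such that
\begin{equation}\label{eq:P}
[P,e_{j,r}]=e_{j,r+1},\qquad [P,f_{j,r}]=-f_{j,r+1},\qquad [P_2,e_{j,r}]=e_{j,r+2}.
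\end{equation}
The coproduct of $P$ is known exactly \cite{GNW}:
\begin{equation}\label{eq:DP}
\Delta P=P\otimes1+1\otimes P-\sum_{\al>0}\hgt(\al)\,f_\al\otimes e_\al .
\end{equation}

Let $\tau$ be the Hopf automorphism which replaces $u$ by $u+d$ in all three series. It fixes $\fg$, and $\tau(P)=P-d\rho^\vee$. We write $M\{l\}$ for the pullback of a module $M$ by $\tau^l$.

The \textbf{loop filtration} of $Y$ puts the generators with index $r$ in degree $r$. Its associated graded Hopf algebra is $U(\fg[t])$. There $\tau$ becomes the identity and $P$ becomes $\rho^\vee t$.

\subsection{Deformations of Demazure modules}
Fix $\bc\in\C^n$ and put $C_i(u)=\prod_{j:\,i_j=i}(u-c_j)=\sum_sC_{i,s}u^s$.

\begin{definition}
For $k\ge0$, let $W_k$ be the $Y$-module generated by a vector $v$ with the relations
\begin{equation}\label{eq:hw}
e_i(u)v=0,\qquad h_i(u)v=\frac{C_i(u+kd)}{C_i(u)}\,v,
\end{equation}
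\begin{equation}\label{eq:frel}
\sum_sC_{i,s}f_{i,r+s}\,v=0\quad(r\ge0),\qquad f_i^{\,kd\la_i/d_i+1}v=0 .
\end{equation}
\end{definition}

The first relation in \eqref{eq:frel} says that $C_i(u)f_i(u)v$ is a polynomial in $u$. We give $W_k$ the filtration induced by the loop filtration, with $v$ in degree $-k\ep(\la)$.

For $\la=\omega_i^\vee$, the simple module with highest weight \eqref{eq:hw} is the Kirillov--Reshetikhin module of length $kd/d_i$ at the node $i$.

\begin{theorem}\label{th:KR}
For $\bc$ outside a countable union of hyperplanes, the simple module with highest weight \eqref{eq:hw} has dimension $\dim D_k$.
\end{theorem}

This combines several known results. For such $\bc$ the simple module is a tensor product of $n$ Kirillov--Reshetikhin modules \cite{GW}. So Theorem \ref{th:geom}(3) reduces the claim to $n=1$. By \cite{GTL} one may pass to the quantum loop algebra. There the Kirillov--Reshetikhin conjecture \cite{N,H}, together with \cite{AK,DFK}, shows that the module has the dimension of its current algebra analogue. That analogue is $D_k$ \cite{FL2}.

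\begin{proposition}\label{pr:flat}
For every $\bc$ we have $\gr W_k\cong D_k$. The modules $W_k$ are the fibres of a free $\C[c_1,\dots,c_n]$-module, and they are simple for a Zariski dense set of $\bc$.
\end{proposition}
\begin{proof}
Regard the $c_j$ as central variables of degree $1$, and let $\mathbb W$ be the $Y[\bc]$-module with the same presentation. Then $\gr\mathbb W/(\bc)$ satisfies the relations of Lemma \ref{le:dem}. By the graded Nakayama lemma, $\mathbb W$ is generated over $\C[\bc]$ by $\dim D_k$ elements.

The simple module with highest weight \eqref{eq:hw} satisfies \eqref{eq:frel}. Indeed, $e_{i,r'}$ sends $\sum_sC_{i,s}f_{i,r+s}v$ to the coefficient of $u^{-1}$ in $u^{r+r'}C_i(u)h_i(u)v$, and this expression is a polynomial. The second relation holds because the module is finite-dimensional.

By Theorem \ref{th:KR}, the fibres of $\mathbb W$ over a dense set therefore have dimension $\dim D_k$ and are simple. Hence $\mathbb W$ is free. For any $\bc$, Lemma \ref{le:dem} now shows that $\gr W_k$ is a quotient of $D_k$ of the same dimension.
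\end{proof}

\subsection{The Kirillov--Reshetikhin algebra}

\begin{lemma}
There is a map of $Y$-modules $\iota_{k,l}\colon W_{k+l}\to W_k\{l\}\otimes W_l$ which sends $v$ to $v\otimes v$.
\end{lemma}
\begin{proof}
By \eqref{eq:cop}, the vector $v\otimes v$ satisfies \eqref{eq:hw} for $k+l$, and
\[
C_i(u)f_i(u)(v\otimes v)=C_i(u+ld)f_i(u+ld)v\otimes v+v\otimes C_i(u)f_i(u)v .
\]
This is a polynomial. The last relation holds because the target is finite-dimensional.
\end{proof}

\begin{definition}
The \textbf{Kirillov--Reshetikhin algebra} is $R=R^\la(\bc)=\bigoplus_kR_k$, where $R_k=W_k^*$, with the product
\[
\psi\phi=(\phi\otimes\psi)\circ\iota_{k,l}\qquad(\psi\in R_l,\ \phi\in R_k).
\]
We let $R_k^{\le a}$ be the annihilator of the part of $W_k$ of degree $\le-a-1$.
\end{definition}

The product is associative, because there is only one map $W_{k+l+m}\to W_k\{l+m\}\otimes W_l\{m\}\otimes W_m$ sending $v$ to $v\otimes v\otimes v$. The group $G$ acts by filtered automorphisms, and $\C^\times$ acts through the level. By \eqref{eq:DP},
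\begin{equation}\label{eq:leibniz}
(\psi\phi)\cdot P=(\psi\cdot P)\phi+\psi\big(\phi\cdot(P-ld\rho^\vee)\big)-\sum_{\al>0}\hgt(\al)(\psi\cdot e_\al)(\phi\cdot f_\al).
\end{equation}

\begin{theorem}\label{th:R}
We have $\gr R=\bar R$. The algebra $R$ is a noetherian Auslander--Gorenstein domain, generated by $R_1$ with quadratic relations. Moreover
\begin{equation}\label{eq:strict}
R_k^{\le a}=\sum_{a_1+\dots+a_k\le a}R_1^{\le a_1}\cdots R_1^{\le a_k}.
\end{equation}
\end{theorem}
\begin{proof}
The map $\iota_{k,l}$ is filtered. Its associated graded is the map of $\fg[t]$-modules $D_{k+l}\to D_k\otimes D_l$ which preserves $v_\la^{\otimes(k+l)}$. This is dual to the multiplication of $\bar R$, so $\gr R=\bar R$.

The filtration of each $R_k$ is finite, and $\bar R_1$ generates $\bar R$. This gives \eqref{eq:strict}. It follows that every quadratic relation of $\bar R$ lifts to a relation of $R$. The algebra defined by the lifted relations has dimension at most $\dim\bar R_k$ in level $k$, so it equals $R$.

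Finally, shift the filtration of $R_k$ by $k\ep(\mu_0)$. This gives a nonnegative filtration of $R$, whose associated graded is a finitely generated commutative Gorenstein domain. The remaining properties lift to $R$ \cite{Bj}.
\end{proof}

By definition, the space of quadratic relations is the annihilator of the submodule of $W_1\{1\}\otimes W_1$ generated by $v\otimes v$.

\section{Quantization of the slices inside a Schubert variety}

\subsection{The GKLO representation}
The shifted Yangian $Y_\mu$ is the subalgebra of $Y$ generated by $Y^\ge$ and the $f_{i,r}$ with $r\ge\mu_i$. By \eqref{eq:cop} we have $\Delta(Y_\mu)\subset Y\otimes Y_\mu$.

Write $\la-\mu=\sum m_i\al_i^\vee$. Let $\C(z)$ be the field of rational functions in the variables $z_{i,s}$, $1\le s\le m_i$. Let $\cD$ be the algebra generated over $\C(z)$ by commuting invertible elements $\beta_{i,s}$, where conjugation by $\beta_{i,s}$ replaces $z_{i,s}$ by $z_{i,s}+d_i$. Orient the Dynkin diagram and set
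\[
Z_i(u)=\prod_s(u-z_{i,s}),\qquad Z_{ij}(u)=\prod_{p=1}^{-a_{ji}}Z_j\big(u-\tfrac12(\al_i,\al_j)-d_jp\big),
\]
\[
E_{i,s}=\frac{\prod_{j\to i}Z_{ij}(z_{i,s})}{d_i^{1/2}Z_i'(z_{i,s})}\,\beta_{i,s}^{-1},\qquad
F_{i,s}=-\frac{\prod_{j\leftarrow i}Z_{ij}(z_{i,s}+d_i)}{d_i^{1/2}Z_i'(z_{i,s})}\,\beta_{i,s}\,C_i(z_{i,s}).
\]
By \cite{GKLO} and \cite[Theorem 4.5]{KWWY}, there is a homomorphism $\Psi\colon Y_\mu\to\cD$ given by
\begin{equation}\label{eq:GKLO}
\begin{gathered}
e_i(u)\mapsto\sum_s\frac1{u-z_{i,s}}E_{i,s},\qquad
\sum_{r\ge0}f_{i,\mu_i+r}u^{-r-1}\mapsto\sum_s\frac1{u-z_{i,s}-d_i}F_{i,s},\\
u^{\mu_i}h_i(u)\mapsto C_i(u)\,\frac{\prod_{j\ne i}Z_{ij}(u)}{Z_i(u)Z_i(u-d_i)} .
\end{gathered}
\end{equation}
Its image is the \textbf{truncated shifted Yangian} $Y^\la_\mu=Y^\la_\mu(\bc)$. The image is fixed pointwise by the group $\mathfrak S=\prod_i\mathfrak S_{m_i}$, which permutes the second indices, and $\Psi(Y^0)=\C[z]^{\mathfrak S}$.

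From now on $Y$, its subalgebras and their quotients carry the \textbf{Kazhdan filtration}, in which the PBW generators with index $r$ have degree $r+1$. We filter $\cD$ by
\[
\deg z_{i,s}=1,\qquad \deg\beta_{i,s}=-m_i-\sum_{j\to i}a_{ji}m_j .
\]
Then $\deg E_{i,s}=1$ and $\deg F_{i,s}=\mu_i+1$, and $\Psi$ is filtered. The algebra $\gr\cD$ is a Poisson subalgebra of the field $\C(z,\beta)$. A bar denotes the symbol of an element.

\begin{theorem}\label{th:slices}\mbox{}
\begin{enumerate}
\item There is an isomorphism of Poisson Hopf algebras $\gr Y\cong\cO(\Gm)$, under which the symbol of $x_{i,r}$ has differential $x_it^r$ at the identity, for $x=e,f,h$. It restricts to $\gr Y_\mu\cong\cO(\Gr_\mu)$.
\item It induces $\gr Y^\la_\mu\cong\cO(\Sl\mu)$, and the map $\gr Y^\la_\mu\to\gr\cD$ is injective.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorems 3.9 and 3.12]{KWWY}. The isomorphism in (2) is proved in \cite[Appendix B]{BFN} in simply-laced type and in \cite[\S\S4--5]{NW} in general. For the injectivity, note that a nonzero Poisson ideal contains a power of $\prod z_{i,s}$, since this function vanishes off the open leaf (see the proof of \cite[Theorem 4.8]{KWWY}).

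From (1) and \eqref{eq:DP} we obtain
\begin{equation}\label{eq:nabla}
\nabla\bar\rho^\vee=\rho^\vee,\qquad \nabla\bar P=\rho^\vee t-\sum_{\al>0}\hgt(\al)\,\bar e_\al\,f_\al .
\end{equation}

\subsection{An intertwining operator}
Define $\Psi_k\colon Y_\mu\to\cD$ by replacing $u$ with $u+kd$ on the right-hand sides of \eqref{eq:GKLO}. This is a homomorphism, since it is the map $\Psi$ for the polynomials $C_i(u+kd)$ followed by the substitution $z\mapsto z-kd$. Its image is again $Y^\la_\mu$. It agrees with $\Psi$ on $e_i$ and on $f_{i,\mu_i}$, and $\Psi_k(P)-\Psi(P-kd\rho^\vee)$ is a scalar.

Consider the element
\[
\Omega=\prod_{i,s}\big(\beta_{i,s}\,C_i(z_{i,s})\big)^{d/d_i}.
\]
Conjugation by $\Omega$ fixes each $\beta_{i,s}C_i(z_{i,s})$ and adds $d$ to every $z_{i,s}$. Therefore
\begin{equation}\label{eq:conj}
\begin{gathered}
\Omega^kE_{i,s}\Omega^{-k}=\frac{C_i(z_{i,s}+kd)}{C_i(z_{i,s})}E_{i,s},\qquad \Omega^kF_{i,s}\Omega^{-k}=F_{i,s},\\
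\Omega^k\,\Psi_k(h_i(u))\,\Omega^{-k}=\frac{C_i(u+kd)}{C_i(u)}\,\Psi(h_i(u)).
\end{gathered}
\end{equation}
With $\nu=\la-\mu$, we also have
\begin{equation}\label{eq:degree}
\deg\Omega=\sum_i\frac d{d_i}m_i\Big(\la_i-m_i-\sum_{j\to i}a_{ji}m_j\Big)=d(\nu,\la)-\tfrac d2(\nu,\nu)=\ep(\la)-\ep(\mu).
\end{equation}

Let $M$ be a finite-dimensional $Y$-module with a vector $v$ satisfying \eqref{eq:hw}. Assume that $v$ spans its weight space and that all other weights are lower. Let $M_\gamma$ be the weight space of weight $kd\la-\gamma$, and call $\gamma$ its \textbf{depth}. The algebra $Y_\mu$ acts on $M\otimes\cD$ on the left through $(\mathrm{id}\otimes\Psi)\Delta$. Put
\[
\sT_yX=y\cdot X-X\,\Psi_k(y)\qquad(y\in Y_\mu,\ X\in M\otimes\cD).
\]
For fixed $X$, the elements $y$ with $\sT_yX=0$ form a subalgebra, and
\begin{equation}\label{eq:comm}
\sT_xX=0\quad\Longrightarrow\quad\sT_x\sT_yX=\sT_{[x,y]}X .
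\end{equation}

For a tuple $\bn=(n_{i,s})$ of nonnegative integers, write $\beta^{-\bn}=\prod\beta_{i,s}^{-n_{i,s}}$ and $|\bn|=\sum n_{i,s}\al_i$. Let
\[
\cM_\eta=\bigoplus_{|\bn|=\gamma+\eta}M_\gamma\otimes\C(z)\beta^{-\bn}\Omega^k .
\]
Let $y\in Y^0$. By \eqref{eq:cop}, the operator $\sT_y$ preserves $\cM_\eta$. It is the sum of an operator $\sT_y^0$ which preserves each summand and of operators which increase the depth. By \eqref{eq:conj},
\begin{equation}\label{eq:top}
\sT^0_y(v\otimes\Omega^k)=0 .
\end{equation}

Let $\pi$ and $\pi_2$ be the eigenvalues of $P$ and $P_2$ on $v$. By \eqref{eq:P}, we have $[\Psi(P),\beta_{i,s}^{-1}]=z_{i,s}\beta_{i,s}^{-1}$ and $[\Psi(P_2),\beta_{i,s}^{-1}]=z^2_{i,s}\beta_{i,s}^{-1}$. Both $P$ and $P_2$ are primitive up to terms which increase the depth. So on the summand indexed by $\bn$, viewed as a left $\C(z)$-vector space,
\begin{equation}\label{eq:diag}
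\begin{aligned}
\sT^0_P&=(P-\pi)+\textstyle\sum n_{i,s}z_{i,s}+\text{constant},\\
\sT^0_{P_2}&=(P_2-\pi_2)+\textstyle\sum n_{i,s}z_{i,s}^2+\text{terms of lower degree in }z .
\end{aligned}
\end{equation}
These are matrices of polynomials in $z$ with scalar leading terms. Thus $\sT^0_P$ is invertible if $\bn\ne0$. Likewise $\sT^0_{P_2}-(\sT^0_P)^2$ is invertible if $\sum n_{i,s}\ge2$, because its leading term $\sum n_{i,s}z_{i,s}^2-(\sum n_{i,s}z_{i,s})^2$ is then nonzero.

\begin{lemma}\label{le:unique}
There is a unique $\Theta\in\cM_0$ with $\sT_P\Theta=0$ whose component of depth zero is $v\otimes\Omega^k$. It is $\mathfrak S$-invariant.
\end{lemma}
\begin{proof}
The operator $\sT^0_P$ is invertible on each summand of $\cM_0$ of nonzero depth. In view of \eqref{eq:top}, we can solve for the components of $\Theta$ uniquely, by induction on the depth. Invariance follows from uniqueness.
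\end{proof}

We write $\Theta_k$ for this element when $M=W_k$.

\begin{theorem}\label{th:inter}
For all $y\in Y_\mu$ we have $y\cdot\Theta_k=\Theta_k\Psi_k(y)$.
\end{theorem}
\begin{proof}
Write $\Theta=\Theta_k$. By \eqref{eq:P}, it is enough to show that $\sT_y\Theta=0$ for $y\in Y^0$, for $y=e_i$ and for $y=f_{i,\mu_i}$.

First let $y\in Y^0$. By \eqref{eq:comm} the element $\sT_y\Theta\in\cM_0$ is killed by $\sT_P$, and by \eqref{eq:top} it has no component of depth zero. So it vanishes by Lemma \ref{le:unique}.

Next let $X=\sT_{e_i}\Theta\in\cM_{\al_i}$. By \eqref{eq:comm} and \eqref{eq:P}, it is killed by $\sT_{P_2}-\sT_P^2$. The diagonal part of this operator is invertible on each summand of $\cM_{\al_i}$ of nonzero depth. So it suffices to show that the depth zero component of $X$ vanishes.

By \eqref{eq:DP}, the component of $\Theta$ of depth $\al_i$ satisfies $\sT_P^0\Theta_{\al_i}=f_iv\otimes\sum_sE_{i,s}\Omega^k$. By \eqref{eq:P} we have $(P-\pi+u)f_i(u)v=f_iv$. Hence
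\[
\Theta_{\al_i}=\sum_s\big(f_i(z_{i,s})v\big)E_{i,s}\Omega^k,
\]
where $f_i(u)v$ is regarded as a rational function of $u$. Since $e_if_i(u)v=(h_i(u)-1)v$, the depth zero component of $X$ is
\[
v\otimes\sum_s\Big(\frac{C_i(z_{i,s}+kd)}{C_i(z_{i,s})}E_{i,s}\Omega^k-\Omega^kE_{i,s}\Big).
\]
This is zero by \eqref{eq:conj}. We now know that $\sT_y\Theta=0$ for all $y\in Y^\ge$.

Finally let $X=\sT_{f_{i,\mu_i}}\Theta$. Its depth zero component is $v\otimes\sum_s[F_{i,s},\Omega^k]$, which vanishes. By \eqref{eq:comm} we have $\sT_{e_{j,r}}X=0$ for all $j$ and $r$. Suppose that $X\ne0$, and let $X_\gamma$ be a nonzero component whose depth has minimal height. By \eqref{eq:cop}, the component of $\sT_{e_{j,r}}X$ of depth $\gamma-\al_j$ is $(e_{j,r}\otimes1)X_\gamma$. So $W_k$ contains a nonzero vector of depth $\gamma\neq0$ which is killed by all $e_{j,r}$. This is impossible if $W_k$ is simple.

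Thus $X=0$ for a dense set of $\bc$. In a basis of the free module of Proposition \ref{pr:flat}, the coefficients of $X$ are rational functions of $\bc$ and $z$. Their denominators are products of shifts of the $z_{i,s}-z_{i,s'}$ and of the determinants of $\sT_P^0$ for $\bn\ne0$. By \eqref{eq:diag}, no value of $\bc$ makes these vanish identically in $z$. So $X=0$ for all $\bc$.
\end{proof}

\subsection{The map to the truncated shifted Yangian}
Define $\theta\colon R\to\cD$ by $\theta(\phi)=(\phi\otimes\mathrm{id})\Theta_k$ for $\phi\in R_k$. Theorem \ref{th:inter} says that
\begin{equation}\label{eq:inter}
\theta(\phi)\,\Psi_k(y)=\sum\Psi(y_{(2)})\,\theta(\phi\cdot y_{(1)}).
\end{equation}

\begin{proposition}
The map $\theta$ is an algebra homomorphism.
\end{proposition}
\begin{proof}
Write $\Theta_k=\sum w\otimes x$ and $\Theta_l=\sum w'\otimes x'$, and put $\Theta'=\sum w\otimes w'\otimes x'x$. We must show that $\Theta'=(\iota_{k,l}\otimes\mathrm{id})\Theta_{k+l}$. We apply Lemma \ref{le:unique} to $M=W_k\{l\}\otimes W_l$, at level $k+l$. Both elements lie in $\cM_0$ and have the required component of depth zero. So it suffices to show that $\sT_P\Theta'=0$.

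By coassociativity and Theorem \ref{th:inter} for $\Theta_l$,
\[
P\cdot\Theta'=\sum\tau^l(P_{(1)})w\otimes w'\otimes x'\,\Psi_l(P_{(2)})\,x .
\]
By \eqref{eq:DP}, the element $(\tau^l\otimes\Psi_l)\Delta P$ differs from $(\mathrm{id}\otimes\Psi)\Delta(P-ld\rho^\vee)$ by a scalar. Theorem \ref{th:inter} for $\Theta_k$ now gives $P\cdot\Theta'=\Theta'g$ for some $g\in\C[z]$. Comparing components of depth zero and using \eqref{eq:top}, we find $g=\Psi_{k+l}(P)$.
\end{proof}

The recursion defining $\Theta_k$ introduces many denominators. Nevertheless we have the following.

\begin{proposition}\label{pr:integral}
The image of $\theta$ lies in $Y^\la_\mu$.
\end{proposition}
\begin{proof}
Write $A=Y^\la_\mu$. We first show that $A\,\C(z)=\cD$, by an argument from the theory of Galois orders \cite{FO}. The subalgebra $\C[z]^{\mathfrak S}\subset A$ acts on the left on the lines $\beta^{\bn}\C(z)$, where now $n_{i,s}\in\Z$, by pairwise distinct characters. So $A\,\C(z)$ is a sum of such lines. It contains $1$, and it is stable under left multiplication by $\sum_sE_{i,s}$ and $\sum_sF_{i,s}$. So it contains all of them.

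Averaging over $\mathfrak S$ and clearing denominators, we find a nonzero $q\in\C[z]^{\mathfrak S}$ with $\theta(R_k)q\subset A$. Let $N=A\,\theta(R_k)$. By \eqref{eq:inter} we have $NA\subset N$. Hence
\[
I=\{a\in A:Na\subset A\}
\]
is a two-sided ideal, and it contains $q$. So $\gr I$ is a nonzero Poisson ideal in $\cO(\Sl\mu)$. By Section \ref{se:poisson}, its zero set has codimension at least $2$.

Let $x\in\cD$ be nonzero with $xI\subset A$. By Theorem \ref{th:slices}(2), we have $\bar x\cdot\gr I\subset\cO(\Sl\mu)$. So $\bar x$ is a rational function on the slice which is regular in codimension one, and it is regular by normality. In particular $\deg x\ge0$. Subtracting an element of $A$ with the same symbol lowers the degree and preserves the condition $xI\subset A$. After finitely many steps we reach zero, so $x\in A$. This applies to every $x\in\theta(R_k)$.
\end{proof}

\begin{remark}
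Let $V$ be any $Y^\la_\mu$-module. Then $\Theta_k$ defines a $Y_\mu$-linear map $V\to W_k\otimes V$, natural in $V$, where $Y_\mu$ acts on the source through $\Psi_k$.
\end{remark}

\subsection{The classical limit}

\begin{proposition}\label{pr:symbol}
The map $\theta$ sends $R_k^{\le a}$ to elements of degree at most $a-k\ep(\mu)$. There is a constant $\kappa\ne0$ such that the induced map $\bar R_k\to\cO(\Sl\mu)$ is $\kappa^k$ times restriction to the slice.
\end{proposition}
\begin{proof}
Put $\Xi=\Theta_k\Omega^{-k}$. By \eqref{eq:DP} and \eqref{eq:conj}, the equation $\sT_P\Theta_k=0$ reads
\[
(P-\pi)\,\Xi+[\Psi(P),\Xi]=\sum_{\al>0}\hgt(\al)\big(f_\al\otimes\Psi(e_\al)\big)\,\Xi .
\]
Filter $W_k\otimes\cD$ by total degree. On the summand indexed by $\bn\ne0$, the operator on the left has symbol $\rho^\vee t+\sum n_{i,s}z_{i,s}$. This symbol is injective, because $\rho^\vee t$ is nilpotent on $D_k$. So the operator raises degrees by exactly one. The operator on the right raises them by at most one. By induction on the depth, $\Xi$ has the same degree as $v\otimes1$. With \eqref{eq:degree}, this proves the first claim.

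By \eqref{eq:nabla}, the symbol $\xi=\bar\Xi\in D_k\otimes\C(z,\beta)$ satisfies
\begin{equation}\label{eq:lax}
\nabla\bar P\cdot\xi+\{\bar P,\xi\}=0,\qquad \{\bar\rho^\vee,\xi_\gamma\}=\hgt(\gamma)\,\xi_\gamma,\qquad \xi_0=v_\la^{\otimes k},
\end{equation}
where $\xi_\gamma$ is the component of depth $\gamma$.

These equations have at most one solution. Indeed, suppose that two solutions differ. In their difference, take a nonzero component of minimal depth $\gamma\ne0$, and then its part of lowest loop degree in $D_k$. The coefficients of this part are killed by
\[
\{\bar P,\cdot\,\}=-\sum z_{i,s}\,\beta_{i,s}\,\partial/\partial\beta_{i,s}.
\]
The kernel of this derivation on $\C(z,\beta)$ is $\C(z)$, because the $z_{i,s}$ are linearly independent over $\mathbb Q$. But $\C(z)$ Poisson commutes with $\bar\rho^\vee$, which contradicts the second equation.

Now consider the function $\xi(x)=(x/p_\la(x))^{\otimes k}$ on $\Sl\mu\subset D_1$. It is a rational function by Lemma \ref{le:linear}, so Theorem \ref{th:slices}(2) lets us regard it as an element of $D_k\otimes\C(z,\beta)$. It is a lift of the $G[t]$-equivariant map $\Sch\to\mathbb P(D_k)$. So \eqref{eq:ham} shows that, for every function $f$, the vector $\nabla f\cdot\xi+\{f,\xi\}$ is a multiple of $\xi$. The multiple can be read off in depth zero. Taking $f=\bar P$ and $f=\bar\rho^\vee$, we find that $\xi$ satisfies \eqref{eq:lax}.

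Thus $\xi=\bar\Xi$, and the induced map sends $\phi\in\bar R_k$ to $\kappa^k\phi|_{\Sl\mu}$, where $\kappa=\bar\Omega/p_\la$. In particular it sends $p_\mu$ to $\kappa$. By Proposition \ref{pr:integral}, $\kappa$ is a regular function of degree zero, so it is a nonzero constant.
\end{proof}

Let $\theta_\mu\colon R\to Y^\la_\mu$ be the homomorphism equal to $\kappa^{-k}\theta$ on $R_k$.

\begin{theorem}\label{th:quot}
The map $\theta_\mu$ is surjective. Its kernel is generated by the elements $\phi-\bar\phi(v_\mu)$ with $\phi\in R_1^{\le\ep(\mu)}$.
\end{theorem}
\begin{proof}
Let $J$ be the ideal generated by these elements. By Proposition \ref{pr:symbol}, if $\phi\in R_1^{\le\ep(\mu)}$ then $\theta_\mu(\phi)$ is the scalar $\bar\phi(v_\mu)$. So $\theta_\mu(J)=0$.

Filter $R$ by shifting the filtration of $R_k$ by $k\ep(\mu)$. By \eqref{eq:strict}, every element of negative degree lies in the ideal generated by $R_1^{\le\ep(\mu)-1}$, and hence in $J$. So the induced filtration of $R/J$ is nonnegative. By Lemma \ref{le:linear}, $\gr(R/J)$ is a quotient of $\cO(\Sl\mu)$. By Proposition \ref{pr:symbol}, the composite
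\[
\cO(\Sl\mu)\twoheadrightarrow\gr(R/J)\longrightarrow\gr Y^\la_\mu=\cO(\Sl\mu)
\]
is the identity. So both maps are isomorphisms, and so is $R/J\to Y^\la_\mu$.
\end{proof}

\begin{corollary}
The commutator of $R$ induces the standard Poisson structure on $\Sch$.
\end{corollary}
\begin{proof}
The induced bracket on $\bar R$ respects the level, so it defines a $G$-invariant Poisson structure on $\Sch$. By Proposition \ref{pr:symbol}, every slice with its standard bracket is a Poisson subvariety. The standard structure has the same two properties. They determine the structure, because the $G$-translates of the slices cover $\Sch$.
\end{proof}

Together with Theorem \ref{th:R}, this proves parts (1) and (2) of Theorem \ref{A}.

\begin{example}\label{ex}
Let $\fg=\mathfrak{sl}_2$ and $\la=\al^\vee$, so that $\Sch$ is a quadric cone in $\mathbb P^3$. We drop the index $i$. For $\mu=0$, the images of $e,f,h$ under $\Psi$ are
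\[
E=\beta^{-1},\qquad F=-\Omega,\qquad H=2z+1-c_1-c_2 .
\]
The module $W_1$ has the basis $v,f_0v,f_1v,f_0^2v$, and
\[
\Theta_1=-v\otimes F+f_0v\otimes(z-c_1-c_2)+f_1v\otimes1+\tfrac12f_0^2v\otimes E .
\]
So $R$ is generated by elements $E,F,H$ and a central element $p$, with the relations
\[
\begin{gathered}
{}[H,E]=2pE,\qquad[H,F]=-2pF,\qquad[E,F]=pH,\\
EF+FE+\tfrac12H^2=\tfrac12\big((c_1-c_2)^2-1\big)p^2 .
\end{gathered}
\]
Setting $p=1$ gives $Y^\la_0$, a central quotient of $U(\mathfrak{sl}_2)$.
\end{example}

\subsection{Simple modules}
Let $I_a$ be the two-sided ideal of $R$ generated by $R_1^{\le a}$.

\begin{lemma}\label{le:central}
The image of $R_1^{\le a}$ in $R/I_{a-1}$ is central.
\end{lemma}
\begin{proof}
We use induction on $a$, starting with $a=\ep(\mu_0)$. Let $\phi\in R_1^{\le a}$ and $\psi\in R_1$. For every $g\in G$ the element $\theta_{\mu_0}(g\phi)$ is a scalar, so $\theta_{\mu_0}(g[\phi,\psi])=0$. By Proposition \ref{pr:symbol}, the symbol of $[\phi,\psi]$ vanishes on all $G$-translates of $\Sl{\mu_0}$. Their union is dense in $\Sch$, so $[\phi,\psi]=0$.

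Suppose that the claim holds for some $a\ge\ep(\mu_0)$. For $\phi\in R_1^{\le a}$ and $\psi\in R_1$, we then have
\[
[\phi,\psi]\in R_1^{\le a-1}R_1+R_1R_1^{\le a-1}.
\]
The element $P$ raises the filtration by one, and $\fg$ preserves it. So \eqref{eq:leibniz} shows that $[\phi,\psi]\cdot P\in I_a$. It also shows that $[\phi,\psi]\cdot P\equiv[\phi\cdot P,\psi]$ modulo $I_a$.

Hence the elements of $R_1$ which are central modulo $I_a$ form a $\fg$-submodule containing $R_1^{\le a}$ and $R_1^{\le a}\cdot P$. The element $\rho^\vee t$ generates $\fg t$ as a $\fg$-module. So by \eqref{eq:gen} this submodule contains $R_1^{\le a+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(3)]
Let $M$ be a simple $R$-module with $R_1M\ne0$. Let $a$ be minimal with $R_1^{\le a}M\ne0$. The module $M$ has countable dimension, so its endomorphisms are scalars. By Lemma \ref{le:central}, $R_1^{\le a}$ therefore acts by scalars. So there is a nonzero vector $x\in D_1$ of loop degree $-a$ such that each $\phi\in R_1^{\le a}$ acts by $\bar\phi(x)$.

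We claim that $x$ lies on the cone $\operatorname{Spec}\bar R$. Let $q\in\operatorname{Sym}^k\bar R_1$ be an element of the ideal of the cone, homogeneous for the loop degree. If its degree is not $ka$, then $q(x)=0$. Otherwise, write $q$ in a homogeneous basis of $\bar R_1$ and lift the basis to $R_1$. This gives an element $\tilde q\in R_k^{\le ka-1}$. By \eqref{eq:strict} it lies in $I_{a-1}$, so it acts by zero.

On the other hand, a monomial of $q$ with a factor of degree less than $a$ vanishes at $x$, and its lift acts by zero. In every other monomial all factors have degree $a$. So $\tilde q$ acts by $q(x)$, which proves the claim.

The line through $x$ is thus a point of $\Sch$ fixed by loop rotation. The fixed locus is the disjoint union of the orbits $Gt^{-\mu}$ for dominant $\mu\le\la$. So $x\in\C^\times Gv_\mu$ for exactly one $\mu$, and $a=\ep(\mu)$. The assignment $M\mapsto x$ is compatible with twisting by $G\times\C^\times$. By Theorem \ref{th:quot}, we have $x=v_\mu$ if and only if the action on $M$ factors through $\theta_\mu$.
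\end{proof}

In Example \ref{ex}, the simple modules on which $p$ acts by a nonzero scalar belong to $\mu=0$. The other nontrivial simple modules are the nonzero points of the cone over the conic $Gt^{-\la}$, and they belong to $\mu=\la$.

\subsection{Quantization of the thick affine Grassmannian}
We now take $\la$ in the coroot lattice and $\mu=0$. Then $\Psi_k=\Psi\circ\tau^k$, and $\Sl0$ is the open subset of $\Sch$ where $p_0\ne0$. By \eqref{eq:DP}, the action \eqref{eq:twisted} satisfies
\begin{equation}\label{eq:ops}
b\triangleleft_kx=[b,x]\quad(x\in\fg),\qquad
b\triangleleft_kP=[b,P]-kd\,b\rho^\vee+\sum_{\al>0}\hgt(\al)\,e_\al[b,f_\al].
\end{equation}
These operators raise the Kazhdan degree by at most $0$ and $1$ respectively. On the associated graded algebra they induce differential operators of order at most one.

\begin{proof}[Proof of Theorem \ref{B}]
(1) By \eqref{eq:inter}, we have $\theta_0(\phi\cdot y)=\theta_0(\phi)\triangleleft_ky$ for $\phi\in R_k$. The slice is dense in $\Sch$, so Proposition \ref{pr:symbol} shows that $\theta_0$ is injective on $R_k$ and that $\gr\theta_0(R_k)=\bar R_k$. By \eqref{eq:gen}, the module $R_k$ is generated by the line $R_k^{\le0}$, which maps onto the scalars. Hence
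\[
W_k^*\cong\theta_0(R_k)=1\triangleleft_kY\subset Y^\la_0 .
\]

Trivialize $\cL^k$ on $\Sl0$ by $p_0^k$. The right action of $\fg[t]$ on sections then becomes an action on $\cO(\Sl0)$ by differential operators of order at most one. The operators induced by \eqref{eq:ops} agree with those of $x$ and $\rho^\vee t$ on the subspace $\bar R_k$. This subspace contains $1$ and generates the algebra, so they agree everywhere.

Let $N$ be a finite-dimensional submodule of $Y^\la_0$ containing $\theta_0(R_k)$. Since $\fg$ and $\rho^\vee t$ generate $\fg[t]$, the space $\gr N$ is a finite-dimensional $\fg[t]$-stable space of rational sections of $\cL^k$. None of these sections has a pole along a divisor in $\Gr^\la$, because an element of $\fg[t]$ transverse to the divisor would produce poles of unbounded order. So $\gr N\subset\bar R_k$ by Theorem \ref{th:geom}, and $N=\theta_0(R_k)$.

(2) Let $L_k^\vee$ be the graded dual of the vacuum module $L_k$. Embed it in $\cO(\Gm)$ by the matrix coefficients $g\mapsto\phi(gv_0^{\otimes k})$. Let $\cR_k'$ be the set of $b\in Y$ whose image in $Y^\la_0(\bc)$ lies in $\theta_0(R_k)$ for all $\la$ and $\bc$. Then $\cR_k'\cR_l'\subset\cR'_{k+l}$. By (1), we have $\cR_k\subset\cR_k'$, and $\cR_k$ maps onto each $\theta_0(R_k)$.

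If $b\in\cR_k'$, then its symbol restricts on each slice $\Sl0$ to an element of $D_k^*$. These elements are homogeneous and compatible as $\la$ varies, so they define an element of $L_k^\vee$. The union of the slices is dense in $\Gm$. Hence $\gr\cR_k'\subset L_k^\vee$.

By the same density, the operators induced by \eqref{eq:ops} act on $L_k^\vee$ as $x$ and $\rho^\vee t$ do. The space $\gr\cR_k$ is stable under them, and it contains $1$, which generates $L_k^\vee$. So $\gr\cR_k\supset L_k^\vee$.

We conclude that $\cR_k=\cR_k'$ and $\gr\cR_k=L_k^\vee$. Finally $L_k^\vee L_l^\vee=L^\vee_{k+l}$, so the inclusion $\cR_k\cR_l\subset\cR_{k+l}$ is an equality.
\end{proof}

\begin{thebibliography}{KWWY}\small

\bibitem[AK]{AK} E.~Ardonne and R.~Kedem, \emph{Fusion products of Kirillov--Reshetikhin modules and fermionic multiplicity formulas}, J. Algebra \textbf{308} (2007).

\bibitem[BHY1]{BHY1} M.~Besson, J.~Hong and H.~Yu, \emph{Tangent spaces of spherical Schubert varieties and counterexamples to the reducedness conjecture}, arXiv:2603.17273.

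\bibitem[BHY2]{BHY2} M.~Besson, J.~Hong and H.~Yu, \emph{Nonreduced Finkelberg--Mirkovi\'c Schubert schemes}, arXiv:2611.27130.

\bibitem[Bj]{Bj} J.-E.~Bj\"ork, \emph{The Auslander condition on noetherian rings}, Lecture Notes in Math. \textbf{1404}, Springer, 1989.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, with appendices by the authors, J.~Kamnitzer, R.~Kodera, B.~Webster and A.~Weekes, Adv. Theor. Math. Phys. \textbf{23} (2019).

\bibitem[DFK]{DFK} P.~Di Francesco and R.~Kedem, \emph{Proof of the combinatorial Kirillov--Reshetikhin conjecture}, Int. Math. Res. Not. (2008).

\bibitem[DFF]{DFF} I.~Dumanski, E.~Feigin and M.~Finkelberg, \emph{Beilinson--Drinfeld Schubert varieties and global Demazure modules}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[DK]{DK} I.~Dumanski and V.~Krylov, \emph{Noncommutative resolutions of affine Schubert varieties in type A and canonical bases}, arXiv:2606.15981.

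\bibitem[EK]{EK} P.~Etingof and D.~Kazhdan, \emph{Quantization of Lie bialgebras, V: Quantum vertex operator algebras}, Selecta Math. \textbf{6} (2000).

\bibitem[FL1]{FL1} G.~Fourier and P.~Littelmann, \emph{Tensor product structure of affine Demazure modules and limit constructions}, Nagoya Math. J. \textbf{182} (2006).

\bibitem[FL2]{FL2} G.~Fourier and P.~Littelmann, \emph{Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions}, Adv. Math. \textbf{211} (2007).

\bibitem[FO]{FO} V.~Futorny and S.~Ovsienko, \emph{Galois orders in skew monoid rings}, J. Algebra \textbf{324} (2010).

\bibitem[GTL]{GTL} S.~Gautam and V.~Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[GTLW]{GTLW} S.~Gautam, V.~Toledano Laredo and C.~Wendlandt, \emph{The meromorphic $R$-matrix of the Yangian}, Progr. Math. \textbf{340}, Birkh\"auser, 2021.

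\bibitem[GW]{GW} S.~Gautam and C.~Wendlandt, \emph{Poles of finite-dimensional representations of Yangians}, Selecta Math. \textbf{29} (2023).

\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev and S.~Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. \textbf{260} (2005).

\bibitem[GNW]{GNW} N.~Guay, H.~Nakajima and C.~Wendlandt, \emph{Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. \textbf{338} (2018).

\bibitem[HLR]{HLR} T.~Haines, J.~Louren\c co and T.~Richarz, \emph{On the normality of Schubert varieties: remaining cases in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024), arXiv:1806.11001.

\bibitem[H]{H} D.~Hernandez, \emph{The Kirillov--Reshetikhin conjecture and solutions of $T$-systems}, J. Reine Angew. Math. \textbf{596} (2006).

\bibitem[HJ]{HJ} D.~Hernandez and M.~Jimbo, \emph{Asymptotic representations and Drinfeld rational fractions}, Compos. Math. \textbf{148} (2012).

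\bibitem[HZ]{HZ} D.~Hernandez and H.~Zhang, \emph{Shifted Yangians and polynomial $R$-matrices}, Publ. Res. Inst. Math. Sci. \textbf{60} (2024), arXiv:2103.10993.

\bibitem[J]{J} A.~Joseph, \emph{Quantum groups and their primitive ideals}, Springer, 1995.

\bibitem[JL]{JL} A.~Joseph and G.~Letzter, \emph{Separation of variables for quantized enveloping algebras}, Amer. J. Math. \textbf{116} (1994).

\bibitem[KMWY]{KMWY} J.~Kamnitzer, D.~Muthiah, A.~Weekes and O.~Yacobi, \emph{Reducedness of affine Grassmannian slices in type A}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem[KWWY]{KWWY} J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra Number Theory \textbf{8} (2014), arXiv:1209.0349.

\bibitem[Ku]{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. \textbf{204}, Birkh\"auser, 2002.

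\bibitem[N]{N} H.~Nakajima, \emph{$t$-analogs of $q$-characters of Kirillov--Reshetikhin modules of quantum affine algebras}, Represent. Theory \textbf{7} (2003).

\bibitem[NW]{NW} H.~Nakajima and A.~Weekes, \emph{Coulomb branches of quiver gauge theories with symmetrizers}, J. Eur. Math. Soc. \textbf{25} (2023), arXiv:1907.06552.

\bibitem[So]{So} Ya.~Soibelman, \emph{The algebra of functions on a compact quantum group, and its representations}, Leningrad Math. J. \textbf{2} (1991).

\end{thebibliography}

\end{document}
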